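# Single-exponential coarse differentiation and sharp nonembeddability for Carnot groups

Claude

*Autonomous unpublished manuscript*

**Abstract.** Li proved that a Lipschitz map between Carnot groups is $\varepsilon$-close to a translated homomorphism on some ball of radius at least $\exp(-\exp(\varepsilon^{-\alpha}))$. We improve this to $\exp(-C\varepsilon^{-p})$, and show that the remaining exponential is necessary. We also prove that the ball of radius $n$ in a nonabelian torsion-free nilpotent group has distortion $\gtrsim\sqrt{\log n}$ in every CAT(0) space and every nonnegatively curved Alexandrov space. In a Carnot group of smaller step $s$, its distortion is $\gtrsim(\log n)^{1/(2s)}$. Both exponents are sharp.

## 1. Introduction

Throughout, $G$ is a Carnot group of step $m$, with Lie algebra $V_1\oplus\dots\oplus V_m$ and an orthonormal basis $X_1,\dots,X_k$ of $V_1$. We write $d$ for the Carnot–Carathéodory metric, $|g|=d(1,g)$, $\delta_r$ for the dilations, and $\pi:G\to V_1$ for the projection. The lower central series is $G=G_1\supset G_2\supset\cdots$. Balls are open, $B_r=B(1,r)$, and $B(x,r)$ has Haar measure $r^Q$.

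A map from $G$ to a Carnot group is *affine* if it is a left translate of a graded (equivalently, Lipschitz) homomorphism. A map to a Banach space is affine if it has the form $v+A\circ\pi$ with $A$ linear. Set
$$\beta_f(x,r)=\frac1r\inf_{T\text{ affine}}\ \sup_{y\in B(x,r)}d(f(y),T(y)).$$
For a finitely generated group $\Gamma$, let $c_Y(B_n^\Gamma)$ be the least bi-Lipschitz distortion of its word ball of radius $n$ in $Y$.

### Previous results

Li [Li1] proved that every 1-Lipschitz $f:B_1\to Y$ has a ball with $\beta_f(x,r)\le\varepsilon$. Here $r\ge\exp(-\varepsilon^{-\alpha})$ if $Y$ is superreflexive, and $r\ge\exp(-\exp(\varepsilon^{-\alpha}))$ if $Y$ is a Carnot group. He also proved distortion bounds for nilpotent groups: $(\log n)^c$ in superreflexive and Alexandrov spaces, and $(\log\log n)^c$ in Carnot groups, with unspecified $c>0$.

For uniformly convex Banach targets the sharp distortion exponent is now known, by work of Austin–Naor–Tessera [ANT], Lafforgue–Naor [LaN] and Ryoo [Ry1]. Dorronsoro-type differentiation theorems for linear targets appear in [HN, FO, Ry1]. Tao [Ta] and Ryoo [Ry2] showed that balls in Carnot lattices embed in a fixed Euclidean space with distortion $O(\sqrt{\log n})$.

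Less is known for nonlinear targets. Chen, Fässler and Zambanini [CFZ] prove Carleson estimates for low-dimensional intrinsic Lipschitz graphs in Heisenberg groups. The best explicit distortion exponents I know come from Markov convexity [Li2, Ga]. For lattices in groups $G$ with a model filiform subquotient of step $m$, Gartland obtains $(\log n)^{\frac1{2s}-\frac1{2m}-o(1)}$ in targets of step $s<m$, and speculates that this is not sharp. Since nonnegatively curved spaces are Markov 2-convex (see [ANN]), his bound with $s=1$ applies to them too.

### New results

To treat continuous and discrete problems together, fix $0<\tau<\frac12$. A *$\tau$-map* is a Borel map $f:B_1\to Y$ with separable range such that
$$d(f(x),f(y))\le d(x,y)+\tau .$$
A 1-Lipschitz map is a $\tau$-map for every $\tau$. Let
$$d\mu=dx\,\frac{dr}r\qquad\text{on }B_{1/2}\times[\tau,\tfrac12].$$
**No constant below depends on $f$ or $\tau$.**

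A Banach space, which we may take to be separable, is *$q$-uniformly convex* if for some $K$
$$\Big\|\frac{u+v}2\Big\|^q+\Big\|\frac{u-v}{2K}\Big\|^q\le\frac{\|u\|^q+\|v\|^q}2 .$$
For Carnot groups $G,H$, Section 4 defines a Łojasiewicz exponent $\ell(G,H)\in[1,\infty)$. It equals $1$ if $G=\mathbb R$, or if $G$ is free of step at least that of $H$.

**Theorem 1 (differentiation).** Let $Y$ be a Carnot group of step $s$ and $p_0=2s\,\ell(G,Y)$, or let $Y$ be $q$-uniformly convex and $p_0=q$. If $p\ge p_0$ and $p>Q$, then every $\tau$-map satisfies
$$\int\beta_f^{\,p}\,d\mu\le C(G,Y,p).$$
Consequently there is $C'$ such that, if $0<\varepsilon<\frac12$ and $\tau\le\exp(-C'\varepsilon^{-p})$, some ball $B(x,r)\subset B_1$ has
$$r\ge\exp(-C'\varepsilon^{-p})\quad\text{and}\quad\beta_f(x,r)<\varepsilon .$$
In particular, this holds for every 1-Lipschitz $f$.

**Theorem 2 (collapse).** Let $|z|\le1$. Every $\tau$-map satisfies
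$$\int\Big(\frac{d(f(x),f(x\delta_rz))}r\Big)^p d\mu\le C$$
in each of the following cases.

* (a) $Y$ is CAT(0) or a nonnegatively curved Alexandrov space, of any dimension; $z\in G_2$; and $p=2$. Here $C$ depends only on $G$.
* (b) $Y$ is a Carnot group of step at most $s$; $z\in G_{s+1}$; and $p=2s$.

**Corollary 3 (nonembeddability).** Assume one of the following.

* (A) $G$ is nonabelian, $Y$ is as in Theorem 2(a), and $p=2$.
* (B) $Y$ is a Carnot group of step $s<m$, and $p=2s$.
* (C) $Y$ is a Carnot group admitting no injective graded homomorphism from $G$, and $p$ is as in Theorem 1.

Then every Lipschitz $f:B_1\to Y$ satisfies
$$\liminf_{d(x,y)\to0}\ \frac{d(f(x),f(y))}{d(x,y)}\Big(\log\frac1{d(x,y)}\Big)^{1/p}=0 .$$
Moreover, every finitely generated torsion-free nilpotent group $\Gamma$ with asymptotic cone $G$ satisfies
$$c_Y(B_n^\Gamma)\gtrsim(\log n)^{1/p}.$$

**Theorem 4 (sharpness).** For every $G$ and $s\ge1$ there are a Carnot group $H$ of step at most $s$ and $c>0$ with the following property. For every $N\ge1$ there is a 1-Lipschitz $f:G\to H$ such that

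* (a) $d(f(x),f(y))\ge cN^{-1/(2s)}d(x,y)$ whenever $2^{-N}\le d(x,y)\le2$;
* (b) $\beta_f(x,r)\ge cN^{-1/(2s)}$ for all $x$ and all $2^{-N}\le r\le1$.

Apply (a) to a rescaled word ball, with $N\asymp\log n$. For every lattice $\Gamma\subset G$ and every $s<m$ we obtain one fixed group $H$ with
$$c_H(B_n^\Gamma)\asymp(\log n)^{1/(2s)} .$$
So (B) is sharp; the case $s=1$ was known [Ta, Ry1, Ry2]. Case (A) is sharp because Hilbert space belongs to both curvature classes, and Assouad's embedding [As] has distortion $O(\sqrt{\log n})$.

By (b), no radius larger than $\exp(-c\varepsilon^{-2s})$ can be guaranteed in Theorem 1 for this target. For the three-dimensional Heisenberg group and targets of step two, every $p>4$ works, and no $p<4$ works in general.

We also remove one exponential from Li's discretization theorem.

**Corollary 5.** Let $H$ be a Carnot group, $p$ as in Theorem 1, and $0<\varepsilon<\frac12$. Suppose a $\delta$-net of $B_1$ embeds in $H$ with distortion $D$, where $\delta\le\exp(-C(D/\varepsilon)^p)$. Then some graded homomorphism $G\to H$ has distortion at most $D/(1-\varepsilon)$.

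I do not determine the optimal exponent in Theorem 1 or in (C) for every pair of groups. The constant in Theorem 2(a) comes from a compactness argument and is not explicit.

## 2. Averaging over positions and scales

We use two standard facts about Carnot groups (see [FS]).

* **(F1)** $|g|\asymp\max_j|(\log g)_j|^{1/j}$, where $(\cdot)_j$ is the component in $V_j$.
* **(F2)** Every $g$ with $|g|\le L$ is a product of at most $C_L$ elements $e^{tX_i}$ with $|t|\le1$.

Extend a $\tau$-map $f$ by the constant $f(1)$ outside $B_1$. Its range has diameter at most $3$. Put
$$d_{x,r}(g,h)=r^{-1}d\big(f(x\delta_rg),f(x\delta_rh)\big).$$
Let $L\ge1$, $x\in B_{1/2}$ and $|g|,|h|\le L$. Treating $r\le1/(2L)$ and $r>1/(2L)$ separately gives
$$d_{x,r}(g,h)\le6L+\tau/r\qquad(r>0).\tag{1}$$

The next lemma is a form of the telescoping argument of [LiN, Li1]. Although $\mu$ has mass of order $\log(1/\tau)$, translations and dilations cause only bounded errors.

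**Lemma 6.** Let $q\ge1$, and let $\Phi:Y^n\to[0,\infty)$ be continuous with $\Phi(y_1,\dots,y_n)\le L\max d(y_i,y_j)$. For $\mathbf g=(g_1,\dots,g_n)$ put
$$I(\mathbf g)=\int r^{-q}\,\Phi\big(f(x\delta_rg_1),\dots,f(x\delta_rg_n)\big)^q\,d\mu .$$
If $|g_i|,|h|\le L$ and $0<\lambda\le L$, then
$$|I(h\mathbf g)-I(\mathbf g)|+|I(\delta_\lambda\mathbf g)-\lambda^qI(\mathbf g)|\le C(G,q,L).$$

*Proof.* Let $u(x,r)$ be the integrand. By (1), both $u(x,r)$ and $u(x\delta_rh,r)$ are at most $C(1+\tau/r)^q$ for $x\in B_{1/2}$.

Haar measure is right invariant, so replacing $\mathbf g$ by $h\mathbf g$ amounts to replacing $B_{1/2}$ by $B_{1/2}\delta_rh$. The symmetric difference of these sets lies in $\{x:||x|-\frac12|\le Lr\}$, which has measure at most $Cr$. The first error is therefore at most $C\int_0^{1/2}r\,\frac{dr}r$.

Next, $I(\delta_\lambda\mathbf g)=\lambda^q\int_{\lambda\tau}^{\lambda/2}\int_{B_{1/2}}u\,dx\,\frac{dr}r$. Each end of the interval contributes an error of at most
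$$C\lambda^q\Big|\int_\lambda^1(1+1/t)^q\,\frac{dt}t\Big|,$$
which is bounded for $0<\lambda\le L$. ∎

Below, $O(1)$ is uniform as long as the group elements and scalars involved stay in bounded sets.

## 3. Linear targets

For Lipschitz maps into Euclidean space, the next statement is a variant of the Dorronsoro theorems of [FO, Ry1]. We need it for $\tau$-maps, and give a direct proof.

**Proposition 7.** Let $f$ be a $\tau$-map into a $q$-uniformly convex space. Define a linear map $A_{x,r}$ on $V_1$ by $A_{x,r}X_i=(f(xe^{rX_i})-f(x))/r$. Then for $|g|\le L$,
$$\int\Big\|\frac{f(x\delta_rg)-f(x)}r-A_{x,r}\pi g\Big\|^qd\mu\le C_L .$$

*Proof.* For $\xi=\sum\xi_gg$ in the group algebra $\mathbb R[G]$ with $\sum\xi_g=0$, define the seminorm
$$[\xi]=\Big(\int r^{-q}\Big\|\sum_g\xi_gf(x\delta_rg)\Big\|^qd\mu\Big)^{1/q}.$$
Lemma 6 applies to $[\xi]^q$. Taking $q$-th roots gives
$$[h\xi]=[\xi]+O(1),\qquad[\delta_\lambda\xi]=\lambda[\xi]+O(1).\tag{2}$$

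*Step 1: horizontal lines.* For $a\in V_1$, uniform convexity and Lemma 6 give
$$(2K)^{-q}[(e^a-1)^2]^q\le\tfrac12[e^a-1]^q+\tfrac12[e^a(e^a-1)]^q-2^{-q}[e^{2a}-1]^q=O(1).$$
Let $u(t)=e^{ta}-1-t(e^a-1)$. Then $u(0)=u(1)=0$, and
$$[u(t+v)+u(t-v)-2u(t)]=[e^{(t-v)a}(e^{va}-1)^2]=O(1).$$
The quantity $S=\sup_{0\le t\le1}[u(t)]$ is finite by (1). Taking $v=\min(t,1-t)$ gives $S\le S/2+O(1)$. Reflecting repeatedly about $0$ and $1$, we get, for $t$ in any bounded interval,
$$[e^{ta}-1-t(e^a-1)]=O(1).\tag{3}$$

*Step 2: reduction to mixed differences.* Let
$$M=\sup\{[(e^a-1)(e^b-1)]:a,b\in V_1,\ |a|,|b|\le1\}<\infty .$$
Write $g=g_1\cdots g_J$ as in (F2). We have the identity
$$g-1-\sum_j(g_j-1)=\sum_{i<j}g_1\cdots g_{i-1}(g_i-1)(g_j-1).$$
With (2) and (3), it yields
$$\Big[g-1-\sum_i\langle\pi g,X_i\rangle(e^{X_i}-1)\Big]\le C_L(M+1).\tag{4}$$
It remains to bound $M$.

*Step 3: absorption.* By (4) and (2), if $c\in G_2$ and $|c|\le\lambda$, then
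$$[c-1]\le C_1\lambda M+O_\lambda(1).$$
For $t\ge1$ and $|a|,|b|\le1$, put $c_t=e^{-b}e^{-ta}e^be^{ta}$. Since $e^{-ta}e^be^{ta}=\exp(e^{-t\,\mathrm{ad}\,a}b)$, the $j$-th layer of $\log c_t$ is $O(t^{j-1})$. So $|c_t|\le Ct^{1-1/m}$ by (F1). Now
$$(e^b-1)(e^{ta}-1)=\delta_t\big((e^a-1)(e^{b/t}-1)\big)+e^{ta}e^b(c_t-1).$$
By (2) and (3), the left side has seminorm $t[(e^b-1)(e^a-1)]+O_t(1)$, and the first term on the right has seminorm at most $M+O_t(1)$. Hence
$$tM\le M+Ct^{1-1/m}M+O_t(1),$$
with $C$ independent of $t$. Fixing $t$ large gives $M=O(1)$. ∎

## 4. Carnot targets

The second exponential in [Li1] arises from taking an $s$-th root at each dyadic subdivision. We instead approximate the horizontal part of $f$ first, and recover the higher layers by a single integration. The principle that horizontal components control vertical ones is also used in [CFZ].

Let $H$ be a Carnot group of step at most $s$. By (F1), on bounded subsets of $H$,
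$$d(y,y')\le C|\log y-\log y'|^{1/s}.\tag{5}$$

**Lemma 8.** Let $\gamma_0,\gamma_1:[0,1]\to H$ be $L$-Lipschitz curves starting at $1$, and let $u=\pi\gamma_1-\pi\gamma_0$. Then
$$|\log\gamma_1(1)-\log\gamma_0(1)|\le C_L\Big(|u(1)|+\int_0^1|u|\,dt\Big).$$

*Proof.* Realize $H$ as a matrix group. For $0\le\theta\le1$, let $\gamma_\theta$ solve $\dot\gamma_\theta=\gamma_\theta v_\theta$ with $\gamma_\theta(0)=1$, where $v_\theta=(\pi\gamma_0)'+\theta\dot u$. Lipschitz curves are horizontal, so for $\theta=0,1$ these are the given curves. Variation of constants and integration by parts give
$$(\partial_\theta\gamma_\theta(1))\gamma_\theta(1)^{-1}=\int_0^1\mathrm{Ad}_{\gamma_\theta}\dot u\,dt=\mathrm{Ad}_{\gamma_\theta(1)}u(1)-\int_0^1\mathrm{Ad}_{\gamma_\theta}[v_\theta,u]\,dt .$$
Since $|v_\theta|\le L$, all the curves stay in a fixed compact set. Integrate in $\theta$. ∎

Let $F$ be the free Carnot group on $V_1$ of step $\max(m,s)$, and let $\Pi:F\to G$ be the quotient map. Every linear $A:V_1\to V_1(H)$ extends to a graded homomorphism $\hat A:F\to H$, which depends polynomially on $A$.

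Given a $\tau$-map $f$ into $H$, let $A_{x,r}$ be the linear map that Proposition 7 associates with $\pi\circ f$. Note that $|A_{x,r}X_i|\le2$. For $g\in F$ define
$$b_g(x,r)=\Big|\log\delta_{1/r}\big(f(x)^{-1}f(x\delta_r\Pi g)\big)-\log\hat A_{x,r}g\Big| .$$

**Proposition 9.** If $|g|\le L$, then $b_g\le C_L$ and $\int b_g^2\,d\mu\le C_L$.

*Proof.* Assume $L\ge1$. The first bound follows from (1), and it lets us discard the scales $r>1/(2L)$. Fix an $L$-Lipschitz curve $\eta:[0,1]\to F$ from $1$ to $g$. For $r\le1/(2L)$ put
$$\sigma(t)=\delta_{1/r}\big(f(x)^{-1}f(x\delta_r\Pi\eta(t))\big).$$
Then $d(\sigma(t),\sigma(t'))\le L|t-t'|+\tau/r$.

Let $n=\lceil r/\tau\rceil$, and let $\gamma_1$ interpolate the points $\sigma(i/n)$ by geodesics. This curve is $(L+2)$-Lipschitz, has the same endpoints as $\sigma$, and stays within $C_L\tau/r$ of $\sigma$. Lemma 8 with $\gamma_0=\hat A_{x,r}\eta$ gives
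$$b_g\le C_L\Big(\frac\tau r+|U(1)|+\int_0^1|U(t)|\,dt\Big),\qquad U(t)=\pi\sigma(t)-A_{x,r}\pi\eta(t).$$
By Proposition 7 with $q=2$, $\|U(t)\|_{L^2(\mu)}\le C_L$ for each $t$. Also $\|\tau/r\|_{L^2(\mu)}\le1$. Apply Minkowski's inequality. ∎

**Proof of Theorem 2(b).** Lift $z$ to an element $g\in F_{s+1}$ of bounded norm. Then $\hat Ag=1$ for every $A$. By (5), $d_{x,r}(1,z)^{2s}\le Cb_g(x,r)^2$. Now use Proposition 9. ∎

### The exponent $\ell$

Choose $g_1,\dots,g_J\in\ker\Pi$ whose logarithms form a basis of the Lie algebra of $\ker\Pi$. Put $P(A)=(\log\hat Ag_j)_j$. The zero set $\mathcal V$ of this polynomial map contains $0$, and consists exactly of those $A$ for which $\hat A$ descends to $G$.

As in [Li1], we use the Łojasiewicz inequality [Ło]: there are $\ell\ge1$ and $C$ such that
$$\operatorname{dist}(A,\mathcal V)^\ell\le C|P(A)|\quad\text{whenever }\max_i|AX_i|\le2 .\tag{6}$$
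Let $\ell(G,H)$ be any such $\ell$. If $\ker\Pi$ is trivial, then $\mathcal V$ is the whole space, and we take $\ell=1$.

### Proof of Theorem 1

Write $\operatorname{avg}_B$ for the mean over a ball $B$. Define $\beta_{(p)}$ in the same way as $\beta_f$, with the supremum replaced by the $L^p$ mean.

*Step 1: the averaged estimate.* We claim that
$$\int\beta_{(p)}^p\,d\mu\le C\qquad(p\ge p_0).\tag{7}$$
For Banach targets, integrate Proposition 7 over $g\in B_1$. The integrand is bounded, so $q$ may be replaced by $p$.

For Carnot targets, choose $A'\in\mathcal V$ nearest to $A_{x,r}$. Since $\Pi g_j=1$, we have $b_{g_j}=|\log\hat A_{x,r}g_j|$. So (6) gives
$$|A'-A_{x,r}|\le C\sum_jb_{g_j}^{1/\ell}.$$
Let $T':G\to H$ be induced by $A'$, and compare $f$ with the affine map $w\mapsto f(x)T'(x^{-1}w)$. Let $y\mapsto\tilde y$ be a continuous section of $\Pi$. By (5), the boundedness of the $b_g$, and $p\ge2s\ell$,
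$$\beta_{(p)}^p\le C\int_{B_1}\Big(b_{\tilde y}+\sum_jb_{g_j}^{1/\ell}\Big)^{p/s}dy\le C\int_{B_1}b_{\tilde y}^2\,dy+C\sum_jb_{g_j}^2 .$$
Proposition 9 now gives (7).

*Step 2: comparing affine maps.* For affine $T,T'$ and any ball $B$,
$$\sup_Bd(T,T')\le C\operatorname{avg}_Bd(T,T').\tag{8}$$
To see this, translate and dilate so that $B=B_1$. For Carnot targets, the layers of $\log(T^{-1}T')$ are polynomials of bounded degree. For such polynomials $R$, compactness gives $\sup_B|R|^{1/j}\le C\operatorname{avg}_B|R|^{1/j}$. Then (8) follows from (F1). For Banach targets, apply the scalar case to norm-one functionals.

*Step 3: chaining.* We have $\beta_f\le2$, and the pairs $(x,r)$ with $|x|+4r>\frac12$ have bounded $\mu$-measure. So consider only the other pairs.

Put $r_j=2^{1-j}r$, and let $n\ge1$ be the largest index with $r_n\ge\tau$. For $y\in B(x,r)$, consider the nested balls $D_0=B(x,2r)$ and $D_j=B(y,r_j)$ for $1\le j\le n$. Let $T_j$ be an affine map attaining $\beta_{(p)}(D_j)$ up to an arbitrarily small error, which we suppress. The map $T_0$ does not depend on $y$. By (8) on $D_j$,
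$$d(T_{j-1}(y),T_j(y))\le Cr_j\big(\beta_{(p)}(D_{j-1})+\beta_{(p)}(D_j)\big).$$
Applying (8) on $D_n$ to $T_n$ and the constant map $f(y)$ gives $d(T_n(y),f(y))\le C\tau$.

For each $w\in D_j$ we have $D_j\subset B(w,2r_j)$, so $\beta_{(p)}(D_j)\le C\beta_{(p)}(w,2r_j)$. Average the $p$-th power of this inequality over $w\in D_j\subset D_0$. Summing along the chain, we obtain
$$\beta_f(x,r)\le C\frac\tau r+C\sum_{j=0}^n2^{-j(1-Q/p)}\Big(\operatorname{avg}_{w\in B(x,2r)}\beta_{(p)}(w,2r_j)^p\Big)^{1/p}.$$
Every pair $(w,2r_j)$ here lies in $B_{1/2}\times[\tau,\frac12]$. By Fubini and (7), the $j$-th term has $L^p(\mu)$ norm at most $C2^{-j(1-Q/p)}$. These norms are summable because $p>Q$. This proves the integral bound.

Finally, if $\tau\le r_0<\frac12$, then $B_{1/2}\times[r_0,\frac12]$ has $\mu$-measure $2^{-Q}\log\frac1{2r_0}$. When this exceeds $C\varepsilon^{-p}$, the set contains a pair with $\beta_f<\varepsilon$. ∎

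## 5. Alexandrov targets: proof of Theorem 2(a)

We subtract a Euclidean term from the averaged squared distance. If the remainder were unbounded, it would have a nonzero homogeneous limit. The curvature inequalities rule this out.

### Quadratic inequalities

Write $d_{ij}=d(x_i,x_j)$. All weights below are nonnegative.

**(I)** In any metric space, $d_{13}^2\le2d_{12}^2+2d_{23}^2$. In Euclidean space, equality holds if $x_2=(x_1+x_3)/2$.

**(II)** In nonnegative curvature, if $w_1+w_2+w_3=1$, then
$$\sum_{1\le i<j\le3}w_iw_jd_{ij}^2\le\sum_{i=1}^3w_id_{0i}^2 .$$
In Euclidean space, equality holds if $x_0=\sum w_ix_i$.

This is the Lang–Schroeder–Sturm inequality [St1]. To verify it, recall that the three comparison angles $\alpha_{ij}$ at $x_0$ sum to at most $2\pi$ [BGP]. The right side minus the left side equals
$$\sum_i w_i^2d_{0i}^2+2\sum_{i<j}w_iw_jd_{0i}d_{0j}\cos\alpha_{ij}.$$
Increase the angles within $[0,\pi]$ until they sum to $2\pi$. This does not increase the expression, and turns it into the squared length of a planar vector.

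**(III)** In a CAT(0) space, if $w_1+w_3=w_2+w_4=1$, then
$$w_1w_3d_{13}^2+w_2w_4d_{24}^2\le w_1w_2d_{12}^2+w_2w_3d_{23}^2+w_3w_4d_{34}^2+w_4w_1d_{41}^2 .$$
In Euclidean space, equality holds if $w_1x_1+w_3x_3=w_2x_2+w_4x_4$.

This is the weighted quadruple inequality [St2]. It follows by applying the CAT(0) inequality
$$d(y,\gamma_t)^2\le(1-t)d(y,\gamma_0)^2+t\,d(y,\gamma_1)^2-t(1-t)d(\gamma_0,\gamma_1)^2\tag{9}$$
along each of the two diagonals.

### The limit function

Let $F$ be the free Carnot group on $V_1$ of step $m$, with quotient map $\Pi:F\to G$. The group $O(k)$ acts on $F$ by isometric graded automorphisms. Using its Haar probability measure, define
$$\Psi(g,h)=\int_{O(k)}\int d_{x,r}(\Pi\theta g,\Pi\theta h)^2\,d\mu\,d\theta .$$
Then $\sqrt\Psi$ is a pseudometric. Put
$$E=\Psi(1,e^{X_1}),\qquad\chi_f(g)=\Psi(1,g)-E|\pi g|^2 .$$
Lemma 6 and $O(k)$-invariance give
$$\begin{gathered}\Psi(g,h)=E|\pi g-\pi h|^2+\chi_f(g^{-1}h)+O(1),\\ \chi_f(\delta_\lambda g)=\lambda^2\chi_f(g)+O(1),\qquad\chi_f(e^a)=O(1)\quad(a\in V_1).\end{gathered}\tag{10}$$
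These errors do not depend on the target.

**Proposition 10.** $\sup_{|g|\le1}|\chi_f(g)|\le C(G)$.

*Proof.* The supremum is finite by (1). Suppose there are $\tau_n$-maps $f_n$ for which these suprema $M_n$ tend to infinity. We may assume that the targets are all CAT(0) or all nonnegatively curved.

Let $\mathbf F$ be the group of bounded sequences in $F$, with $|g|=\sup_n|g_n|$. Define $\mathbf F_j$ and $\mathbf V_j$ similarly from the lower central series and the layers of $F$. All operations are termwise. By (F2), the elements $e^a$ with $a\in\mathbf V_1$ generate $\mathbf F$.

Fix a free ultrafilter $\mathcal U$ and set
$$\chi(g)=\lim_{\mathcal U}\chi_{f_n}(g_n)/M_n .$$
By (10) the limit is finite, and
$$\chi(g^{-1})=\chi(g),\quad\chi(\delta_\lambda g)=\lambda^2\chi(g),\quad|\chi(g)|\le|g|^2,\quad\chi(e^a)=0\ \ (a\in\mathbf V_1).$$
Choosing $g_n$ nearly extremal shows that $\chi\not\equiv0$. If $\pi g=\pi h$, then $\chi(g^{-1}h)=\lim_{\mathcal U}\Psi_n(g_n,h_n)/M_n$. Hence $\chi\ge0$ on $\mathbf F_2$, and $\sqrt\chi$ is subadditive there.

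*Transfer principle.* Take one of (I)–(III) that is valid in the targets, with fixed weights. Take points $x_i\in\mathbf F$ whose projections $\pi x_i$ satisfy its Euclidean equality condition. Then the inequality holds with $\chi(x_i^{-1}x_j)$ in place of $d_{ij}^2$. Indeed, it holds for $\Psi_n$ by integration. The terms containing $E$ in (10) cancel exactly, and the errors disappear after division by $M_n$.

In particular, (I) gives
$$\chi(gh)\le2\chi(g)+2\chi(h)\qquad\text{if }\pi g=\pi h.\tag{11}$$

We will show that $\chi\equiv0$, a contradiction. For $c\in\mathbf F_2$ and $a\in\mathbf V_1$, put
$$h_{c,a}(t)=\chi(ce^{ta}).$$
We use freely that a locally bounded midpoint convex function on $\mathbb R$ is convex.

**Step 1. If every $h_{c,a}$ is affine, then $\chi\ge0$ and $\chi(ce^a)=\chi(c)$.**

Let $0<\rho=|c|\le1$ and $h=h_{c,a}$. Then $|h(0)|\le\rho^2$ and $|h(\rho)|\le\rho^2(1+|a|)^2$. Since $h$ is affine, $|\chi(ce^a)|=|h(1)|\le C_a\rho$.

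Given $g\in\mathbf F$, let $g^{(j)}=\delta_{2^{-j}}(g^{2^j})$. By (11) and homogeneity, $\chi(g^{(j)})$ is nonincreasing in $j$. The $i$-th layer of $\log g^{(j)}$ is $2^{j(1-i)}(\log g)_i$. So $g^{(j)}=c^{(j)}e^{\pi g}$ with $|c^{(j)}|\to0$, and therefore
$$\chi(g)\ge\lim_j\chi(g^{(j)})=0 .$$
Each $h_{c,a}$ is now affine and nonnegative, hence constant.

**Step 2. Nonnegative curvature.**

Fix $t\in\mathbb R$ and $u>0$, and write $h=h_{c,a}$. For small $\lambda>0$, apply (II) with
$$x_0=1,\quad x_1=e^{ua},\quad x_2=e^{-ua},\quad x_3=(ce^{ta})^{-1},$$
and weights $w_{1,2}=\frac12(1-\lambda\pm\lambda t/u)$, $w_3=\lambda$. The equality condition holds, so
$$\lambda w_1h(t+u)+\lambda w_2h(t-u)\le\lambda h(t).$$
Dividing by $\lambda$ and letting $\lambda\to0$ shows that $h$ is concave.

Applying (11) to $e^{ta}c^{-1}$ and $ce^{ta}$ gives $h(-t)+h(t)\ge0$. A nonnegative concave function on $\mathbb R$ is constant. Thus $h(t)+h(-t)$ is constant, and $h$ is affine. By Step 1, $\chi\ge0$.

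Now apply (II) with equal weights to $x_0=1$, $x_1=g^{-1}$, $x_2=g'$ and $x_3=e^{\pi g-\pi g'}$. Dropping two nonnegative terms gives
$$\chi(gg')\le3\chi(g)+3\chi(g').$$
So the zero set of $\chi$ is a subgroup containing every $e^a$. Hence $\chi\equiv0$.

In the remaining steps the targets are CAT(0).

**Step 3. On $\mathbf F_2$, the function $\chi$ is invariant under conjugation by $\mathbf F$.**

As in [Pa, Li1], we play convexity of the distance against sublinear divergence of horizontal lines. By (9), the distance from $y$ to the midpoint of $x$ and $z$ is at most
$$\Delta(x,y,z)=\big(\tfrac12d(x,y)^2+\tfrac12d(y,z)^2-\tfrac14d(x,z)^2\big)^{1/2}.$$
Convexity of the distance between geodesics then gives
$$d(y,y')\le\tfrac12d(x,x')+\tfrac12d(z,z')+\Delta(x,y,z)+\Delta(x',y',z').$$
For the image of a triple $(ge^{-a},g,ge^a)$, the integral of $\Delta^2/r^2$ is $O(1)$ by (10). So Minkowski's inequality gives
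$$\sqrt{\Psi(g,g')}\le\tfrac12\sqrt{\Psi(ge^{-a},g'e^{-a})}+\tfrac12\sqrt{\Psi(ge^a,g'e^a)}+O(1).$$
Take $g=e^{ta}$ and $g'=ce^{ta}$, with increment $ua$, and pass to the limit. It follows that $\kappa(t)=\chi(e^{-ta}ce^{ta})^{1/2}$ is convex.

As $|t|\to\infty$, the $j$-th layer of $e^{-t\,\mathrm{ad}\,a}\log c$ is $O(|t|^{j-2})$. Hence $\kappa(t)=o(|t|)$ by (F1), and $\kappa$ is constant. This proves the claim, since the $e^a$ generate $\mathbf F$.

**Step 4. Every $h_{c,a}$ is affine.**

Apply (III) to
$$x_1=e^{ua},\quad x_2=(ce^{ta})^{-1},\quad x_3=e^{-ua},\quad x_4=1,$$
with $w_2=\lambda$ and $w_{1,3}=\frac12(1\mp\lambda t/u)$. For $h=h_{c,a}$ this gives
$$\lambda(1-\lambda)h(t)\le\lambda w_1h(t+u)+\lambda w_3h(t-u).$$
Dividing by $\lambda$ and letting $\lambda\to0$ shows that $h$ is convex.

Next apply (III), with all weights $\frac12$, to the points $1,\ e^{ta},\ ce^{ta},\ c$. By Step 3,
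$$h_{c,a}(t)+h_{c^{-1},a}(t)\le\chi(e^{-ta}ce^{ta})+\chi(c)=2\chi(c).$$
The left side is convex and bounded above, hence constant. Both summands are therefore affine. Step 1 now gives $\chi(ce^a)=\chi(c)$.

**Step 5. The function $\chi$ vanishes on $\mathbf F_3$.**

We use descending induction, starting from $\mathbf F_{m+1}=\{1\}$. Suppose $j\ge3$ and $\chi$ vanishes on $\mathbf F_{j+1}$. By subadditivity, $\chi$ is constant on the cosets of $\mathbf F_{j+1}$ in $\mathbf F_2$.

For $a\in\mathbf V_1$ and $b\in\mathbf V_{j-1}$,
$$e^{t[a,b]}\equiv(e^{ta}e^be^{-ta})e^{-b}\pmod{\mathbf F_{j+1}}.$$
Since $e^b\in\mathbf F_2$, Step 3 and homogeneity give
$$t^{1/j}\chi(e^{[a,b]})^{1/2}\le2\chi(e^b)^{1/2}\qquad\text{for all }t>0.$$
So $\chi(e^{[a,b]})=0$. These elements generate $\mathbf F_j$ modulo $\mathbf F_{j+1}$, which completes the induction.

**Step 6. The second layer.**

By Steps 4 and 5, $\chi(g)=\chi(\exp(\log g)_2)$ for every $g$. Fix $a,b\in\mathbf V_1$, and put $z=[a,b]$ and $\sigma=\chi(e^z)\ge0$. Homogeneity and symmetry give $\chi(e^{tz})=|t|\sigma$. Consider
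$$x_1=e^{3a+2z},\qquad x_2=e^{3b-\frac32z},\qquad x_3=e^{-a},\qquad x_4=e^{-b+\frac12z},$$
with $w_1=w_2=\frac14$ and $w_3=w_4=\frac34$. Both weighted averages of the projections are zero, so (III) transfers. By the Baker–Campbell–Hausdorff formula, the second layers are:

| $ij$ | 12 | 23 | 34 | 41 | 13 | 24 |
|---|---|---|---|---|---|---|
| $(\log x_i^{-1}x_j)_2$ | $-8z$ | $0$ | $0$ | $0$ | $-2z$ | $2z$ |

Thus (III) reads
$$\tfrac3{16}\cdot2\sigma+\tfrac3{16}\cdot2\sigma\le\tfrac1{16}\cdot8\sigma,$$
which forces $\sigma=0$. The elements $e^{[a,b]}$ generate $\mathbf F_2$ modulo $\mathbf F_3$. So $\chi$ vanishes on $\mathbf F_2$, and hence everywhere by Step 4. ∎

**End of the proof of Theorem 2(a).** It remains to remove the average over $O(k)$. For $c\in F_2$, put $\phi(c)=\|d_{x,r}(1,\Pi c)\|_{L^2(\mu)}$. Proposition 10 and (10) give
$$\int_{O(k)}\phi(\theta c)^2\,d\theta\le C\qquad(|c|\le2).$$
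Haar measure on $F_2$ is $O(k)$-invariant, so $\int_{\{c\in F_2:|c|\le2\}}\phi^2\,dc\le C$.

Lift $z$ to $\tilde z\in F_2$ with $|\tilde z|\le1$, by lifting a geodesic. The triangle inequality and Lemma 6 give
$$\phi(\tilde z)\le\phi(c)+\phi(c^{-1}\tilde z)+O(1)\qquad(c\in F_2,\ |c|\le1).$$
Averaging over these $c$ gives $\phi(\tilde z)\le C$. ∎

## 6. Proofs of the corollaries

**Proof of Corollary 3.** Suppose a $\tau$-map satisfies $d(f(x),f(y))\ge\omega(d(x,y))$ for a Borel function $\omega\ge0$. We claim that
$$\int_\tau^{1/2}\Big(\frac{\omega(r/2)}r\Big)^p\frac{dr}r\le C.\tag{12}$$
In cases (A) and (B), use Theorem 2 with $|z|=\frac12$. In case (C), the kernel of any graded homomorphism is nontrivial and dilation invariant, so it contains some $z$ with $|z|=\frac12$. The corresponding affine maps take equal values at $x$ and $x\delta_rz$. Hence $\omega(r/2)\le2r\beta_f(x,r)$, and Theorem 1 gives (12).

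For Lipschitz $f$, rescale the target and let $\tau\to0$. The integral in (12) diverges if $\omega(t)=\eta t(\log\frac1t)^{-1/p}$ for small $t$, whatever $\eta>0$ is. This proves the first assertion.

For the second, we use the theorem of Breuillard and Le Donne [BLD]. It states that, for some $\gamma>0$, the space $(B_n^\Gamma,d_\Gamma/n)$ is within Gromov–Hausdorff distance $Cn^{-\gamma}$ of the unit ball of the asymptotic cone, with its sub-Finsler metric. That metric is bi-Lipschitz equivalent to $d$. So there are maps $\iota_n:B_1\to B_n^\Gamma$ with
$$c\,d(x,y)-Cn^{-\gamma}\le\frac{d_\Gamma(\iota_nx,\iota_ny)}n\le Cd(x,y)+Cn^{-\gamma}.$$
We may take $\iota_n$ constant on the cells of a fine finite Borel partition.

Let $u:B_n^\Gamma\to Y$ have distortion $D$, with $n$ large. Rescaling the target preserves both curvature classes, and on a Carnot group it is realized by a dilation. After rescaling, $f=u\circ\iota_n$ is a $\tau$-map with $\tau=n^{-\gamma}$. We can take $\omega(t)=c't/D$ for $t\ge C'\tau$, and $\omega(t)=0$ otherwise. Then (12) gives $D^{-p}(\gamma\log n-O(1))\le C$. ∎

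**Proof of Corollary 5.** Normalize the embedding to be 1-Lipschitz, and compose it with a Borel nearest-point map onto the net. This gives a $\tau$-map $f$, with $\tau=2\delta$, such that $d(f(x),f(y))\ge d(x,y)/D-\tau$.

Put $\eta=\varepsilon/(12D)$. If $C$ is large, Theorem 1 provides a ball with $\beta_f(x,r)<\eta$ and $\tau\le\eta r$. Let $T$ be the homomorphism in the affine approximation. Comparing the values at $x$ and $x\delta_rg$ gives
$$\frac1{2D}-3\eta\le|Tg|\le\frac12+3\eta\qquad(|g|=\tfrac12).$$
By homogeneity, $T$ has distortion at most $D\frac{1+\varepsilon/2}{1-\varepsilon/2}\le\frac D{1-\varepsilon}$. ∎

## 7. Sharpness: proof of Theorem 4

We build a vector-valued function scale by scale and then take its jet. The coloured nets come from [As]. Adding orthogonal increments is the strategy of [Ta, Ry2]. We impose orthogonality only at the centre of each bump, in the spirit of Uchiyama [Uc], which avoids Nash–Moser iteration. Jet groups [Wa] were used for related purposes in [Ga].

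The degree of a polynomial on $G$ means its homogeneous degree. For a word $I=(i_1,\dots,i_j)$, write $X_I=X_{i_1}\cdots X_{i_j}$ for the left-invariant derivative. For smooth $u$, let $P_yu$ be its Taylor polynomial [FS, Chapter 1]. This is the unique polynomial of degree at most $s-1$ with $X_IP_yu(y)=X_Iu(y)$ for all $|I|\le s-1$. We have
$$\begin{gathered}|P_yu(x)|\le C\sum_{|I|<s}|X_Iu(y)|\,d(x,y)^{|I|},\\ |u(x)-P_yu(x)|\le Cd(x,y)^s\max_{|I|=s}\sup_\gamma|X_Iu|,\end{gathered}\tag{13}$$
where $\gamma$ is a geodesic from $y$ to $x$. The first bound follows by scaling, and the second by integrating $s$ times along $\gamma$.

**Lemma 11.** Fix $d_0\ge s$. There are $\nu,c,C$, depending only on $G,s,d_0$, such that for each integer $N\ge1$ some smooth $w:G\to\mathbb R^\nu$ satisfies:

1. $|X_Iw|\le C\sqrt N$ for $|I|=s$;
2. $|w(x)-P_yw(x)|\ge c\,d(x,y)^s$ whenever $2^{-N}\le d(x,y)\le2$;
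3. $\sup_{B(x,r)}|w-R|\ge cr^s$ whenever $2^{-N}\le r\le1$ and $R$ is a polynomial map of degree at most $d_0$.

*Proof.* Fix a smooth $\varphi$ supported in $B_2$ and equal to $1$ on $\overline{B_1}$. In the supremum norm on $B_3$, it has distance $c_0>0$ from the polynomials of degree at most $d_0$.

For $1\le j\le N+2$, put $\rho_j=2^{-j}$ and choose a maximal $\rho_j$-separated set $Z_j\subset G$. By doubling, we can colour $Z_j$ with $C(G)$ colours so that points of the same colour are more than $20\rho_j$ apart.

Fix a large integer $M$. The map $w$ has one block of coordinates $\mathbb R^{k^s+1}$ for each colour and each residue class modulo $M$. In a given block, $w=\sum_jw_j$, where $j$ runs over the residue class and
$$w_j(x)=\rho_j^s\sum_z\varphi\big(\delta_{1/\rho_j}(z^{-1}x)\big)\,v_{j,z}.$$
Here $z$ runs over the points of $Z_j$ of the given colour, so the supports are disjoint. Write $w_{<j}$ and $w_{>j}$ for the sums over coarser and finer scales in the block. Inductively in $j$, choose $v_{j,z}$ to be a unit vector orthogonal to the $k^s$ vectors $X_Iw_{<j}(z)$ with $|I|=s$.

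In the following estimates the constants do not depend on $M$. For $|I|\le s+1$ we have $|X_Iw_j|\le C\rho_j^{s-|I|}$. Summing geometric series gives
$$|X_Iw_{>j}|\le C2^{-M}\rho_j^{s-|I|}\qquad(|I|<s),\tag{14}$$
and $|X_Iw_{<j}|\le C2^{-M}/\rho_j$ for $|I|=s+1$. The latter bound and the choice of $v_{j,z}$ give
$$|\langle X_Iw_{<j},v_{j,z}\rangle|\le C2^{-M}\quad\text{on }B(z,20\rho_j)\qquad(|I|=s).\tag{15}$$

For $|I|=s$, (15) implies $|X_I(w_{<j}+w_j)|^2\le|X_Iw_{<j}|^2+C$ everywhere. Summing over scales and blocks proves 1.

For 2, choose $j$ with $4\rho_j\le d(x,y)<8\rho_j$, and $z\in Z_j$ with $d(x,z)\le\rho_j$. Work in the block of $(j,z)$. There $w_j(x)=\rho_j^sv_{j,z}$, and $w_j$ vanishes near $y$. By (13)–(15),
$$\langle w(x)-P_yw(x),v_{j,z}\rangle\ge(1-C2^{-M})\rho_j^s .$$

For 3, choose $j$ with $4\rho_j\le r<8\rho_j$, and $z$ as before. On $B(z,3\rho_j)\subset B(x,r)$, the same estimates give
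$$\langle w,v_{j,z}\rangle=\rho_j^s\varphi\big(\delta_{1/\rho_j}(z^{-1}\,\cdot\,)\big)+\langle P_zw_{<j},v_{j,z}\rangle+O(2^{-M}\rho_j^s).$$
This function has distance at least $(c_0-C2^{-M})\rho_j^s$ from the polynomials of degree at most $d_0$.

Choosing $M$ large, independently of $N$, proves 2 and 3. ∎

**The target group.** Let $\mathcal P$ be the space of $\mathbb R^\nu$-valued polynomials on $G$ of degree at most $s-1$. The group $\bar G=G/G_{s+1}$ acts on $\mathcal P$ by $(L_gP)(y)=P(g^{-1}y)$. Form $H^+=\mathcal P\rtimes\bar G$, with product
$$(P,g)(P',g')=(P+L_gP',gg').$$
The automorphisms $(P,g)\mapsto(\lambda^sP\circ\delta_{1/\lambda},\delta_\lambda g)$ grade $H^+$, with weights in $\{1,\dots,s\}$. The first layer is the sum of $V_1$ and the homogeneous polynomials of degree $s-1$.

Let $H$ be the subgroup generated by the first layer. It is a Carnot group of step at most $s$. By homogeneity and compactness,
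$$|P(1)|\le C\,|(P,g)|^s\qquad\text{for }(P,g)\in H.\tag{16}$$

Suppose $y\mapsto(S_y,g_y)$ is a left translate of a graded homomorphism $G\to H^+$. Then $y\mapsto S_y(y)$ is a polynomial map. Its degree is bounded in terms of $G$ and $s$ alone, because $\mathcal P$ is a direct sum of $\nu$ copies of the scalar module. Take $d_0\ge s$ to be such a bound, and then take $\nu$ from Lemma 11. Thus $H$ does not depend on $N$.

**The map.** Put $u=w/\sqrt N$ and $J(x)=(P_xu,\bar x)$. Then
$$J(x)^{-1}J(y)=\big(L_{x^{-1}}(P_yu-P_xu),\ \bar x^{-1}\bar y\big).\tag{17}$$
Let $\dot P$ be the derivative of $P_yu$ along $y=xe^{tX_i}$ at $t=0$. Differentiating the identity $X_IP_yu(y)=X_Iu(y)$ gives
$$X_I\dot P(x)=\begin{cases}0,&|I|\le s-2,\\X_iX_Iu(x),&|I|=s-1.\end{cases}$$
So $L_{x^{-1}}\dot P$ is homogeneous of degree $s-1$, and it is bounded by Lemma 11(1). Thus $J$ sends horizontal curves to horizontal curves, increasing speed by at most a constant factor. It follows that $f=J(1)^{-1}J$ takes values in $H$ and is $C$-Lipschitz.

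The polynomial in (17) takes the value $P_yu(x)-u(x)$ at the identity. By (16) and Lemma 11(2),
$$d(f(x),f(y))^s\ge cN^{-1/2}d(x,y)^s$$
in the required range. This is (a).

For (b), let $T:G\to H$ be affine, and write $J(1)T(y)=(S_y,g_y)$. The polynomial component of $f(y)^{-1}T(y)$ takes the value $S_y(y)-u(y)$ at the identity. By (16) and Lemma 11(3),
$$\sup_{B(x,r)}d(f,T)^s\ge c\sup_{y\in B(x,r)}|S_y(y)-u(y)|\ge c'N^{-1/2}r^s .$$
Composing $f$ with a fixed dilation makes it 1-Lipschitz. ∎
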